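\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}
\newenvironment{proof}{\noindent\textbf{Proof\ }}{\hspace*{\fill}$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title{Breaking the square-root bound for Paley graphs in fixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an interpolation theorem for polynomials whose exponents have restricted digits. We deduce that if $q$ is a non-square power of a fixed odd prime and every element of $A+B$ is a square in $F_q$, then $\min(|A|,|B|)=o(\sqrt q)$. In particular, the Paley graphs of these orders have clique number $o(\sqrt q)$. For many multiplicative subgroups of larger index we save a power of $q$.
\end{abstract}

\section{Introduction}

Let $q=p^n$ with $p$ prime. For a divisor $d\geqslant2$ of $q-1$, let $\Gamma_d$ be the group of non-zero $d$-th powers in $F_q$. We ask how large two sets $A,B\subset F_q$ can be if
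\begin{equation}\label{eq:basic}
A+B\subset\Gamma_d\cup\{0\}.
\end{equation}
This is an extreme form of the sum-product problem of Bourgain, Katz and Tao \cite{BKT}, since a whole sum set is confined to a set closed under products. The best known case is $d=2$, $q\equiv1\pmod4$ and $B=-A$. Then (\ref{eq:basic}) says that $A$ is a clique of the Paley graph, in which two elements of $F_q$ are adjacent when their difference is a square. We write $\omega(q)$ for the clique number of this graph.

The classical answer comes from eigenvalues. In the language of incidences, the eigenvalue estimate reads as follows.

\begin{theorem}(\cite{Vinh})\label{t:vinh}
The number of incidences between a set $P$ of points and a set $L$ of lines in $F_q^2$ is at most $|P||L|/q+\sqrt{q|P||L|}$.
\end{theorem}

The same computation shows that there is at least one incidence once $|P||L|\geqslant Cq^3$. Under (\ref{eq:basic}), no point of $A\times(F_q^*\setminus\Gamma_d)$ lies on a line $y=\gamma(x+b)$ with $\gamma\in\Gamma_d$ and $b\in B$. Hence
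\begin{equation}\label{eq:sqrt}
\min(|A|,|B|)=O_d(\sqrt q).
\end{equation}
If $d=2$ and $q$ is a square, the subfield $A=B=F_{\sqrt q}$ shows that (\ref{eq:sqrt}) is sharp. If $q$ is not a square, the truth is expected to be far smaller, and improving (\ref{eq:sqrt}) is a long-standing problem (see \cite{CL}). Progress has been confined to the constant factor.

\begin{theorem}(\cite{HP,DSW,Yip})\label{t:hp}
Let $p\equiv1\pmod4$. Then $\omega(p)\leqslant(\sqrt{2p-1}+1)/2$, and $\omega(p^{2m+1})\leqslant p^m\lceil\sqrt{p/2}\,\rceil$ for all $m\geqslant0$.
\end{theorem}

Other limitations of the eigenvalue method have recently been overcome. Lewko \cite{Lewko1} and Miao and Xie \cite{MX} proved the sharp Szemer\'edi-Trotter theorem over prime fields. Li \cite{Li} and Lewko \cite{Lewko2} constructed two-source extractors with exponentially small error at every positive entropy rate. These results do not address (\ref{eq:basic}).

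We show that, in any fixed odd characteristic, the order of magnitude in (\ref{eq:sqrt}) is attained for $d=2$ only when $q$ is a square. The tool is an interpolation theorem, which we state first. For an integer $E\geqslant0$, let $V(E)\subset F_q[x]$ be the span of the monomials $x^e$ such that each base-$p$ digit of $e$ is at most the corresponding digit of $E$. Put $\nu(E)=\dim V(E)$. For $A\subset F_q$, let $z_E(A)$ be the dimension of the space of polynomials in $V(E)$ that vanish on $A$. Clearly $z_E(A)=0$ if $|A|>E$. For one particular $E$, we show that $z_E(A)$ stays small for sets much smaller than $E$.

\begin{theorem}\label{t:int}
Let $p$ be an odd prime, let $s\geqslant1$ be an integer and put $w=p^{3s+7}$. Let $q=p^n$ with $n$ odd. Suppose that $\log_{10}n\geqslant3w^{w^2+1}$, or that $n$ is prime and $\log_{10}n\geqslant3w$. Put $E=(\sqrt{pq}+1)/2$. If $A\subset F_q$ and
\[
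|A|\geqslant2\Bigl(\frac{p+1}{2p}\Bigr)^{s}\sqrt{pq},
\]
then $z_E(A)<\nu(E)/4$.
\end{theorem}

Combined with a comparison of ranks, this gives our main result.

\begin{theorem}\label{t:main}
For every odd prime $p$ there are constants $c,C>0$ with the following property. Let $q=p^n$, where $n$ is odd and sufficiently large in terms of $p$. If $A,B\subset F_q$ and every element of $A+B$ is a square, then
\[
\min(|A|,|B|)\leqslant\frac{C\sqrt q}{(\log\log\log q)^{c}}.
\]
If $n$ is prime, the denominator can be replaced by $(\log\log q)^c$.
\end{theorem}

\begin{corollary}\label{c:paley}
Fix an odd prime $p$, and let $q$ tend to infinity through the odd powers of $p$.
\begin{enumerate}
\item If $p\equiv1\pmod4$, then $\omega(q)=o(\sqrt q)$.
\item If $p\equiv3\pmod4$, then every transitive subtournament of the Paley tournament on $F_q$ has $o(\sqrt q)$ vertices.
\end{enumerate}
\end{corollary}

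To our knowledge, this is the first bound of the form $o(\sqrt q)$ for an infinite family of Paley graphs. For subgroups of larger index, the comparison of ranks alone often saves a power of $q$.

\begin{theorem}\label{t:power}
Let $p$ be any prime, let $q=p^n$ and let $d\geqslant2$ divide $q-1$. Let $f$ be the order of $p$ modulo $d$. For $1\leqslant j<d$, let $a_0,\dots,a_{f-1}$ be the base-$p$ digits of $j(p^f-1)/d$, and put
\[
\alpha=\prod_{i=0}^{f-1}(a_i+1),\qquad\beta=\prod_{i=0}^{f-1}(p-a_i),\qquad\theta=\frac{\log\alpha}{\log(\alpha\beta)}.
\]
Then (\ref{eq:basic}) implies $\min(|A|,|B|)\leqslant p^{3f}q^{\theta}$.
\end{theorem}

\begin{corollary}\label{c:power}
\begin{enumerate}
\item If $d\geqslant3$ divides $p-1$, then (\ref{eq:basic}) implies $\min(|A|,|B|)\leqslant p^3q^\theta$ for some $\theta=\theta(p,d)<1/2$. For example, $\theta(7,3)=\log3/\log15<0.406$.
\item Let $f\geqslant3$, $d=2^f-1$ and $q=2^{fm}$ with $\gcd(m,f)=1$. Then the largest value of $\min(|A|,|B|)$ under (\ref{eq:basic}) lies between $q^{1/f}$ and $8^fq^{1/f}$.
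\end{enumerate}
\end{corollary}

Our method needs $n$ to be large compared with $p$. It gives nothing for prime fields, and we do not obtain a power saving for $d=2$.

Several ingredients have precedents. Hanson and Petridis \cite{HP} and Yip \cite{Yip} also start from the fact that $x^{m+(q-1)/2}=x^m$ on the squares, which they use in Stepanov's method. Counting digits by Lucas' theorem is the usual way to compute the $p$-rank of a Paley graph (see \cite{BvE}). The extremal choice in Lemma \ref{l:sparse} is modelled on the Harder-Narasimhan filtration, and its conclusion resembles Friedgut's theorem \cite{Friedgut} on functions of small influence. Dirichlet's approximation theorem was used to count roots of sparse polynomials in \cite{CFK} and \cite{BSS}.

\section{Interpolation: Proof of Theorem \ref{t:int}}

Throughout this section $p$ is odd, $K=F_q$ and $h=(p-1)/2$. Note that $h+2\leqslant p$. The digit of an integer in \emph{position} $i$ is the coefficient of $p^i$ in its base-$p$ expansion. A polynomial, or a vector of polynomials, \emph{uses} position $i$ if some exponent occurring in it has a non-zero digit there.

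The proof has two parts. If many elements of $V(E)$ vanish on $A$, we find a polynomial that uses few positions and vanishes on half of $A$. We then show that such a polynomial has far fewer than $\sqrt q$ roots when $n$ is odd.

For each position $i$, a vector $f\in K[x]^R$ can be written uniquely as
\[
f=\sum_{e=0}^{p-1}x^{ep^i}f_e,
\]
where no $f_e$ uses position $i$. We call the $f_e$ the \emph{$i$-components} of $f$. They depend $K$-linearly on $f$, and they use only positions that $f$ uses.

Fix $k\geqslant1$. For $S\subset\{0,\dots,k-1\}$, let $W_S$ be the span of the monomials $x^e$ with $e<p^k$ whose digits are at most $h+1$ in the positions of $S$ and at most $h$ elsewhere. We write $\dim$ for dimension over $K$ and $\rank$ for the dimension of a vector space over $K(x)$.

\begin{lemma}\label{l:sparse}
Let $s\geqslant1$ and $1\leqslant R\leqslant p^s$. Let $U_0$ be a $K(x)$-subspace of $K(x)^R$ with
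\[
\dim\bigl(U_0\cap W_{\{0\}}^R\bigr)\geqslant\frac R4\dim W_{\{0\}}.
\]
Then $U_0$ contains a non-zero vector of polynomials of degree less than $p^k$ that uses at most $(s+2)p^{2s+6}$ positions.
\end{lemma}

\begin{proof}
Put $L=s+2$ and $\tau=p^{-s-6}$. For a $K(x)$-subspace $U\subset U_0$ and a set $S$ with $0\in S\subset\{0,\dots,k-1\}$, define
\[
\Psi(U,S)=\frac{\dim(U\cap W_S^R)}{\dim W_S}-\frac18\rank U-\tau|S|.
\]
This function takes finitely many values. Fix a pair $(U,S)$ at which it is largest, and put $M=U\cap W_S^R$ and $D=\dim W_S$. We have
\[
\Psi(U,S)\geqslant\Psi(U_0,\{0\})\geqslant R/8-\tau>0.
\]
Hence $M\neq0$ and $|S|\leqslant R/\tau\leqslant p^{2s+6}$. If $U'$ is a proper $K(x)$-subspace of $U$, then $\Psi(U',S)\leqslant\Psi(U,S)$, so $M\cap U'$ has codimension at least $D/8$ in $M$. In other words,
\begin{equation}\label{eq:stable}
\text{a $K$-subspace of $M$ of codimension less than $D/8$ spans $U$ over $K(x)$.}
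\end{equation}
For $0\leqslant i<k$, let $N_i$ be the space of those $f\in M$ whose $i$-components all lie in $U$. These components then lie in $M$.

\medskip\noindent\emph{Step 1. If $i\notin S$, then $N_i$ has codimension at most $p^2\tau D$ in $M$.}

For $0\leqslant e\leqslant h+1$, let $M^{(e)}$ consist of the vectors in $U\cap W_{S\cup\{i\}}^R$ whose exponents all have digit at most $e$ in position $i$. Thus $M^{(h)}=M$. Put $M^{(-1)}=0$ and $u_e=\dim M^{(e)}/M^{(e-1)}$. For $e\leqslant h$, multiplication by $x^{p^i}$ causes no carry on $M^{(e)}$, and it embeds $M^{(e)}/M^{(e-1)}$ in $M^{(e+1)}/M^{(e)}$. Hence $u_0\leqslant u_1\leqslant\dots\leqslant u_{h+1}$.

Since $\dim W_{S\cup\{i\}}=D(h+2)/(h+1)$, the inequality $\Psi(U,S\cup\{i\})\leqslant\Psi(U,S)$ gives
\[
\tau\geqslant\frac{(h+1)\dim M^{(h+1)}}{(h+2)D}-\frac{\dim M^{(h)}}{D}
=\frac{1}{(h+2)D}\sum_{e=0}^{h}(u_{h+1}-u_e).
\]
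So $u_{h+1}-u_0\leqslant(h+2)\tau D$. Now $N_i=\bigoplus_{e=0}^hx^{ep^i}M^{(0)}$, and its codimension in $M$ is
\[
\sum_{e=0}^h(u_e-u_0)\leqslant h(h+2)\tau D\leqslant p^2\tau D.
\]

Call a position $i$ \emph{good} if the $L$ positions $i-L+1,\dots,i$ all belong to $\{0,\dots,k-1\}\setminus S$. In the next two steps $i$ is good and $g=i-L+1$.

\medskip\noindent\emph{Step 2. The space $U$ is spanned by vectors of $M$ that use none of the positions $g,\dots,i$.}

We define subspaces $M=M_0\supset M_1\supset\dots\supset M_L$. Given $f\in M_j$, take components successively in the $j$ positions $g,\dots,g+j-1$. This produces at most $p^j$ vectors, each depending linearly on $f$, and by induction they all lie in $M$. (For $j=0$ the only such vector is $f$.) Let $M_{j+1}$ consist of those $f\in M_j$ for which all these vectors lie in $N_{g+j}$.

By Step 1, $M_{j+1}$ has codimension at most $p^{j+2}\tau D$ in $M_j$. So $M_L$ has codimension at most $p^{L+2}\tau D=D/p^2<D/8$ in $M$, and it spans $U$ by (\ref{eq:stable}). Each element of $M_L$ is a $K[x]$-combination of its iterated components. These lie in $M$ and use none of the positions $g,\dots,i$.

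\medskip\noindent\emph{Step 3. We have $N_i=M$.}

Let $r=\rank U$. If $r=R$ there is nothing to prove. Otherwise take a basis of $U$ as in Step 2, and regard it as an $r\times R$ matrix. By expanding minors of order $r+1$, we see that $U$ is defined by linear equations $f\cdot\xi=0$ in which each entry of $\xi$ is zero or, up to sign, an $r\times r$ minor of this matrix.

The exponents occurring in the basis are congruent modulo $p^{i+1}$ to integers in $[0,p^g)$. Since $Rp^g\leqslant p^{g+s}=p^{i-1}$, the exponents occurring in $\xi$ are congruent modulo $p^{i+1}$ to integers in $[0,p^{i-1})$.

Let $f\in M$ have $i$-components $f_e$. As $i-1\notin S$, the exponents occurring in $f_e$ are congruent modulo $p^{i+1}$ to integers in $[0,(h+1)p^{i-1})$. Since $(h+2)p^{i-1}\leqslant p^i$, the polynomial $f_e\cdot\xi$ does not use position $i$. The identity
\[
0=f\cdot\xi=\sum_ex^{ep^i}(f_e\cdot\xi)
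\]
is therefore an expansion into $i$-components, and so $f_e\cdot\xi=0$ for every $e$. This holds for each of the equations, so $f_e\in U$.

\medskip
To finish, take any non-zero $f\in M$. For each good position $i$ in turn, replace $f$ by one of its non-zero $i$-components. By Step 3 we stay in $M$, and we end with a non-zero vector that uses no good position. Since $0\in S$, every position below $k$ that is not good belongs to $\{j,\dots,j+L-1\}$ for some $j\in S$. There are at most $L|S|\leqslant(s+2)p^{2s+6}$ such positions.
\end{proof}

The next lemma is where the parity of $n$ is used. For even $n$, the polynomial $x^{\sqrt q}-x$ uses only the positions $0$ and $n/2$ and has $\sqrt q$ roots. We need the following form of B\'ezout's theorem (see \cite{Fulton}): if $t$ polynomials in $t$ variables are given, the number of their common zeros at which the Jacobian matrix is invertible is at most the product of their degrees.

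\begin{lemma}\label{l:roots}
Let $w\geqslant2$ be an integer and let $n$ be odd. Put $T=10^{w^{w^2+1}}$; if $n$ is prime we may take $T=10^w$ instead. Suppose that $n>T$. Then a non-zero polynomial in $K[x]$ of degree less than $p^{(n+1)/2}$ that uses at most $w$ positions has at most
\[
(wp^2)^{T+1}\,q^{\frac12-\frac3{10T}}
\]
roots in $F_q$.
\end{lemma}

\begin{proof}
Let $J\subset\{0,\dots,(n-1)/2\}$ be the set of positions used. Our polynomial has the form $F[x]:=F\bigl((x^{p^j})_{j\in J}\bigr)$, where $F\in K[X_j:j\in J]$ is non-zero and has degree at most $p-1$ in each variable.

We first choose an integer $H\geqslant1$ with $(10H)^w\leqslant T$ such that
\begin{equation}\label{eq:gap}
\text{no difference of two elements of $J$ has order in $(H,(10H)^w]$ in $\mathbb Z/n\mathbb Z$.}
\end{equation}
If $n$ is prime, take $H=1$. In general, put $H_1=1$ and $H_{m+1}=(10H_m)^w$, so that $\log_{10}H_{m+1}\leqslant w^{m+1}$. The differences have fewer than $w^2$ distinct orders, so one of the intervals $(H_m,H_{m+1}]$ with $m\leqslant w^2$ contains none of them. Take $H=H_m$.

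By Dirichlet's theorem there are integers $t$ and $r_j$ with $1\leqslant t\leqslant(10H)^w$ such that the numbers $\theta_j=j-r_jn/t$ satisfy
\[
|\theta_j|\leqslant\frac{n}{10Ht}\qquad(j\in J).
\]

We may assume that $F$ is not constant. Among the indices $j$ such that $X_j$ occurs in $F$, let $J_0$ be the set of those with the least value of $\theta_j$. Put $j_0=\max J_0$ and $F'=\partial F/\partial X_{j_0}$. Then $F'\neq0$, because $F$ has degree less than $p$ in $X_{j_0}$. We claim that
\begin{equation}\label{eq:claim}
\bigl|\{x\in F_q:F[x]=0,\ F'[x]\neq0\}\bigr|\leqslant(wp^2)^{t}q^{\frac12-\frac3{10H}}.
\end{equation}
The remaining roots of $F[x]$ are roots of $F'[x]$, to which the same claim applies. The total degree of $F$ is less than $wp$, so we reach a non-zero constant after fewer than $wp$ steps. Since $t,H\leqslant T$, the lemma follows from (\ref{eq:claim}).

For $j\in J_0$ we have $(j_0-j)t=(r_{j_0}-r_j)n$. Put $\rho=j_0-\min J_0$. Then $\kappa=\rho t/n$ is an integer, and the order $o$ of $\rho$ in $\mathbb Z/n\mathbb Z$ divides $t$. By (\ref{eq:gap}), $o\leqslant H$. Now $o$ is odd, and $\rho$ is a multiple of $n/o$ that is less than $n/2$. Hence
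\begin{equation}\label{eq:rho}
\rho\leqslant\frac n2-\frac n{2o}\leqslant\frac n2-\frac n{2H}.
\end{equation}

For $u\in\mathbb Z$ put $b(u)=\lfloor un/t\rfloor$ and $\phi(u)=un/t-b(u)$. To $x\in F_q$ we attach the elements
\[
y_u=x^{p^{j_0+b(u)}},
\]
where powers of the Frobenius map are read modulo $n$. Both $y_u$ and $\phi(u)$ depend only on $u$ modulo $t$. The point $y=(y_0,\dots,y_{t-1})$ determines $x$. We shall write down $t$ equations for $y$, in variables $Y_u$ indexed modulo $t$.

Let $X_j$ occur in $F$, and put $r_j'=r_j-r_{j_0}$. Then
\[
\bigl(x^{p^j}\bigr)^{p^{b(u)}}=y_{u+r_j'}^{\,p^{e(j,u)}},
\]
where
\begin{equation}\label{eq:e}
e(j,u)=j-j_0+b(u)-b(u+r_j')=(\theta_j-\theta_{j_0})+\phi(u+r_j')-\phi(u).
\end{equation}
This is an integer greater than $-1$, so $0\leqslant e(j,u)\leqslant n/(5Ht)+1$.

For $0\leqslant u<t$, let $\Phi_u(Y)$ be obtained from $F$ by raising its coefficients to the power $p^{b(u)}$ and substituting $Y_{u+r_j'}^{p^{e(j,u)}}$ for $X_j$. Also define $\Lambda_u$ as below. We have
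\[
\Phi_u(y)=F[x]^{p^{b(u)}},\qquad\deg\Phi_u\leqslant wp^2p^{n/(5Ht)},
\]
\[
\Lambda_u(Y):=Y_u-Y_{u-1}^{\,p^{b(u)-b(u-1)}},\qquad\Lambda_u(y)=0.
\]
If $F[x]=0$, then $y$ is a solution of the system
\begin{equation}\label{eq:system}
\Lambda_u=0\quad(0\leqslant u<\kappa),\qquad\Phi_u=0\quad(\kappa\leqslant u<t).
\end{equation}

We show that the Jacobian matrix of (\ref{eq:system}) at $y$ is invertible when $F'[x]\neq0$. Order the indices $0,\dots,t-1$ by increasing $\phi(u)$, and break ties by increasing $u$. Since $t\leqslant n$, we have $b(u)-b(u-1)\geqslant1$, so the gradient of $\Lambda_u$ is the $u$-th unit vector. In the gradient of $\Phi_u$, the variable $X_j$ contributes only if $e(j,u)=0$, and then only in column $u+r_j'$. There are three cases.
\begin{itemize}
\item If $j=j_0$, the contribution is $F'[x]^{p^{b(u)}}\neq0$, in column $u$.
\item If $j\notin J_0$, then $\theta_j>\theta_{j_0}$, and (\ref{eq:e}) with $e(j,u)=0$ gives $\phi(u+r_j')<\phi(u)$. So the column precedes $u$.
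\item If $j\in J_0$ and $j\neq j_0$, then $r_j'=(j-j_0)t/n$ lies in $[-\kappa,-1]$. Hence $\phi(u+r_j')=\phi(u)$, and $0\leqslant u+r_j'<u$ because $u\geqslant\kappa$. Again the column precedes $u$.
\end{itemize}
The Jacobian matrix is thus triangular with non-zero diagonal.

The product of the degrees of $\Lambda_0,\dots,\Lambda_{\kappa-1}$ is $p^{b(\kappa-1)-b(-1)}=p^\rho$. By B\'ezout's theorem, the left side of (\ref{eq:claim}) is at most $p^\rho(wp^2)^tp^{n/(5H)}$. Together with (\ref{eq:rho}), this proves (\ref{eq:claim}).
\end{proof}

\begin{proof}(of Theorem \ref{t:int})
Put $\ell=(n+1)/2$, $k=\ell-s$ and $R=(h+1)^s$. The hypothesis on $A$ says that $|A|\geqslant2Rp^k$. The number $E=(p^\ell+1)/2$ has digit $h+1$ in position $0$ and digit $h$ in positions $1,\dots,\ell-1$.

Let $t_1,\dots,t_R$ be the integers $\sum_{i=k}^{\ell-1}e_ip^i$ with $0\leqslant e_i\leqslant h$. Define a $K[x]$-linear map $\pi:K[x]^R\to K[x]$ by
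\[
\pi(f_1,\dots,f_R)=\sum_{j=1}^Rx^{t_j}f_j.
\]
It is injective on vectors whose entries have degree less than $p^k$, and it maps $W_{\{0\}}^R$ onto $V(E)$.

Suppose that $z_E(A)\geqslant\nu(E)/4$. Let $U_0$ be the $K(x)$-span of the vectors $f\in W_{\{0\}}^R$ such that $\pi(f)$ vanishes on $A$. Then $U_0$ satisfies the hypothesis of Lemma \ref{l:sparse}. Let $v\in U_0$ be the vector that the lemma provides. The polynomial $\pi(v)$ is non-zero and has degree less than $p^\ell$. The number of positions it uses is at most
\[
(s+2)p^{2s+6}+s\leqslant p^{3s+7}=w.
\]

Choose a basis $f^{(1)},\dots,f^{(r)}$ of $U_0$ from the spanning vectors above, and let $\Delta$ be a non-zero $r\times r$ minor of it. Then $\deg\Delta<Rp^k$. By Cramer's rule, $\Delta v$ is a $K[x]$-combination of the $f^{(i)}$, so $\Delta\cdot\pi(v)$ vanishes on $A$. Hence the number of roots of $\pi(v)$ in $F_q$ is at least
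\[
|A|-Rp^k\geqslant Rp^k\geqslant p^{-s}\sqrt q.
\]

Now apply Lemma \ref{l:roots}, with $T$ chosen according to which hypothesis on $n$ holds. In both cases $n\geqslant T^3$ and $T\geqslant10w$. Comparing the two bounds and taking logarithms to base $p$, we get
\[
\frac{3n}{10T}\leqslant(T+1)(3s+9)+s\leqslant2Tw\leqslant\frac{T^2}5.
\]
This contradicts $n\geqslant T^3$.
\end{proof}

\section{Sum sets in subgroups: Proofs of Theorems \ref{t:main}, \ref{t:power} and Corollaries \ref{c:paley}, \ref{c:power}}

In this section $p$ is any prime. For $E\geqslant1$, let $M_E$ be the matrix $\bigl((a+b)^E\bigr)_{a\in A,\,b\in B}$ over $F_q$. Note that $\nu(E)=\prod_i(E_i+1)$, where the $E_i$ are the base-$p$ digits of $E$.

\begin{lemma}\label{l:rank}
We have $\nu(E)-z_E(A)-z_E(B)\leqslant\rank M_E\leqslant\nu(E)$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the set of exponents $e$ with $x^e\in V(E)$. By Lucas' theorem, $\binom Ee$ is non-zero modulo $p$ exactly when $e\in\mathcal E$. The map $e\mapsto E-e$ permutes $\mathcal E$. So the binomial theorem gives $M_E=X_AQX_B^{\mathsf T}$, where $X_A=(a^e)_{a\in A,\,e\in\mathcal E}$, the matrix $X_B$ is defined in the same way, and $Q$ is an invertible matrix of order $\nu(E)$. This gives the upper bound. The matrices $X_A$ and $X_B$ have ranks $\nu(E)-z_E(A)$ and $\nu(E)-z_E(B)$, and the lower bound follows from Sylvester's rank inequality.
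\end{proof}

If (\ref{eq:basic}) holds and the positive integers $E,E'$ are congruent modulo $(q-1)/d$, then $M_E=M_{E'}$. Lemma \ref{l:rank} then gives
\begin{equation}\label{eq:key}
z_E(A)+z_E(B)\geqslant\nu(E)-\nu(E').
\end{equation}
Both theorems come from choosing $E$ small and $E'$ with $\nu(E')<\nu(E)$.

\medskip
\begin{proof}(of Theorem \ref{t:main})
Let $h=(p-1)/2$ and $\ell=(n+1)/2$. Take
\[
E=\frac{p^\ell+1}2,\qquad E'=E+\frac{q-1}2=p^\ell\cdot\frac{p^{\ell-1}+1}2.
\]
Then $\nu(E)=(h+2)(h+1)^{\ell-1}$ and $\nu(E')=(h+2)(h+1)^{\ell-2}\leqslant\nu(E)/2$. By (\ref{eq:key}), one of $z_E(A)$ and $z_E(B)$ is at least $\nu(E)/4$. So for every $s$ allowed in Theorem \ref{t:int},
\begin{equation}\label{eq:final}
\min(|A|,|B|)<2\Bigl(\frac{p+1}{2p}\Bigr)^s\sqrt{pq}\leqslant2\Bigl(\frac23\Bigr)^s\sqrt{pq}.
\end{equation}
The first hypothesis on $n$ in that theorem holds when $w^3\leqslant\log\log n$, where $w=p^{3s+7}$. The largest such $s$ is $\frac19\log_p\log\log n-O(1)$. If $n$ is prime, it is enough that $3w\leqslant\log_{10}n$, and we may take $s=\frac13\log_p\log n-O(1)$. Since $n=\log_pq$, substituting these values in (\ref{eq:final}) gives the two bounds.
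\end{proof}

If $A$ is a clique of the Paley graph, then every element of $A+(-A)$ is a square. In a transitive subtournament we can list the vertices as $x_1,\dots,x_m$ so that $x_j-x_i$ is a square whenever $i<j$, and then take $A=\{x_j:j>m/2\}$ and $B=\{-x_i:i\leqslant m/2\}$. Thus Theorem \ref{t:main} gives both parts of Corollary \ref{c:paley}.

\medskip
\begin{proof}(of Theorem \ref{t:power})
Note that $f$ divides $n$. Put $m=n/f$ and $N=j(p^f-1)/d$. Then $1\leqslant N\leqslant p^f-2$, $\nu(N)=\alpha$ and $\nu(p^f-1-N)=\beta$. Also $\alpha\beta\geqslant p^f$, because $(a+1)(p-a)\geqslant p$ for $0\leqslant a\leqslant p-1$.

Let $k=\lfloor\theta m\rfloor+3$, so that $p^{fk}\leqslant p^{3f}q^\theta$. If $k\geqslant m$, the bound is trivial. Otherwise put
\[
E=p^{fk}-\frac{j(p^{fk}-1)}d,\qquad E'=E+\frac{j(q-1)}d=p^{fk}\Bigl(1+\frac{j(p^{f(m-k)}-1)}d\Bigr).
\]
In base $p^f$, the number $E$ has lowest digit $p^f-N$, followed by $k-1$ digits equal to $p^f-1-N$. The number $E'/p^{fk}$ has lowest digit $N+1$, followed by $m-k-1$ digits equal to $N$. Therefore
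\[
\nu(E)\geqslant\beta^{k-1},\qquad\nu(E')\leqslant p^f\alpha^{m-k-1}.
\]
Since $k>\theta m+2$, we have $(\alpha\beta)^k>\alpha^m(\alpha\beta)^2$, and so
\[
\beta^{k-1}>\alpha^3\beta\cdot\alpha^{m-k-1}\geqslant p^f\alpha^{m-k-1}.
\]
Thus $\nu(E)>\nu(E')$. By (\ref{eq:key}), some non-zero polynomial in $V(E)$ vanishes on $A$ or on $B$. Hence $\min(|A|,|B|)\leqslant E<p^{fk}\leqslant p^{3f}q^\theta$.
\end{proof}

For Corollary \ref{c:power} we take $j=1$. If $d\geqslant3$ divides $p-1$, then $f=1$ and
\[
\alpha=1+\frac{p-1}d<p-\frac{p-1}d=\beta,
\]
so $\theta<1/2$. If $p=2$ and $d=2^f-1$, then $\alpha=2$, $\beta=2^{f-1}$ and $\theta=1/f$, which gives the upper bound in the second part. When $\gcd(m,f)=1$, the number $d$ is coprime to $2^m-1$, so it divides $(q-1)/(2^m-1)$. Then $A=B=F_{2^m}$ satisfies (\ref{eq:basic}), which gives the lower bound.

\end{document}
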